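\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xcolor}
\usepackage{mdframed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathsf{OPT}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}:}

\title{A Tight Round--Approximation Tradeoff for\\
Subadditive Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Welfare maximization in combinatorial auctions is a central test case for how much
\emph{interaction} a market needs. There are $m$ items and $n$ bidders with private subadditive
valuations, and in each round all bidders simultaneously announce messages of polynomial length.
Dobzinski, Nisan, and Oren [STOC'14] obtained a polylogarithmic approximation in $O(\log m)$ rounds,
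and Assadi [EC'17] proved that this needs $\Omega(\log m/\log\log m)$ rounds. With no limit on the
rounds, Feige's algorithm gives a $2$-approximation.

\smallskip
We determine what lies between these results. For polynomially related $n$ and $m$, and every $r$
from $C\log n/\log\log n$ to $n$, where $C$ is a constant, the best approximation ratio achievable in
$r$ rounds is
\[
\Theta\Big(\sqrt{\log n/\log r}\Big).
\]
In particular, every constant approximation needs \emph{polynomially many} rounds. For XOS bidders,
in contrast, we get a constant approximation in $O(\log n)$ rounds.

\smallskip
The protocol adapts the desire-levels of Ghaffari's distributed maximal independent set algorithm
[SODA'16], together with their local analysis. Each bidder has a desire-level for each item, and each
bidder--item pair spends most of its time in good rounds, whatever happens elsewhere in the market.
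The lower bound turns the worst case of this analysis into a hard instance.
\end{abstract}

\section{Introduction and Related Work}

In a market, the information needed for a good allocation is scattered among the participants.
For combinatorial auctions with subadditive bidders, the \emph{amount} of communication needed to
collect it is well understood. Polynomial communication suffices for a $2$-approximation of the
optimal welfare, by Feige~\cite{Feige}, and no better constant is possible, by Dobzinski, Nisan, and
Schapira~\cite{DNS}. Feige's algorithm, however, solves a linear program through a long sequence of
adaptive queries. Dobzinski, Nisan, and Oren~\cite{DNO} asked how many \emph{rounds} are really
needed, and their question was pursued by Alon, Nisan, Raz, and Weinstein~\cite{ANRW} and by
Assadi~\cite{Assadi}.

We use their model. Bidder $i\in[n]$ privately holds a monotone valuation $v_i$ on the subsets of
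$[m]$, with $v_i(\emptyset)=0$ and integer values of polynomially many bits. It is
\emph{subadditive}: $v_i(S\cup S')\le v_i(S)+v_i(S')$. In each round, all bidders simultaneously write
a message of a prescribed length on a public board. Local computation is free, public and private
randomness are allowed, and bidders follow the protocol. At the end, a planner who sees only the
board outputs disjoint bundles $S_1,\dots,S_n$, whose \emph{welfare} is $\sum_i v_i(S_i)$. A protocol
has \emph{ratio} $\alpha$ if on every input its expected welfare is at least $\OPT/\alpha$, where
$\OPT$ is the maximum welfare. Throughout, $\log$ has base $2$, and $n$ and $m$ are sufficiently large.

\subsection{The Power of More Rounds}

Dobzinski et al.~\cite{DNO} gave an $r$-round protocol with ratio $\tilde O(r\,m^{1/(r+1)})$.
Assadi~\cite{Assadi} proved a lower bound of $\Omega(m^{1/(2r+1)}/r)$.\footnote{We ignore the
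difference of one round between finding an allocation and estimating the welfare.} Together, these
describe the first $\log m/\log\log m$ rounds fairly well, but they say little about later rounds.
The upper bound never drops below order $\log m$, and the lower bound becomes trivial. To our
knowledge, a $2$-approximation in $O(\log m)$ rounds had not been ruled out, and a ratio of
$o(\log m)$ was not known for any polylogarithmic number of rounds.

\begin{mdframed}[backgroundcolor=gray!10]
\textbf{Interaction Question}: How fast does the ratio improve once the logarithmic threshold is
passed, and how many rounds does it take to become a constant?
\end{mdframed}

Our first result is a simple protocol whose ratio does not depend on the number of items.

\begin{theorem}\label{thm:upper}
There is a constant $C$ such that, whenever $C\log n/\log\log n\le r\le n$, there is an $r$-round
protocol for subadditive bidders with polynomial communication and ratio $O(\sqrt{\log n/\log r})$.
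\end{theorem}

The starting point is Ghaffari's algorithm for maximal independent set~\cite{Ghaffari}. There, each
node has a \emph{desire-level} that moves up and down multiplicatively. Its rises are paid for by its
falls, and this bookkeeping shows that each individual node sees many \emph{golden rounds}, even if
the distant parts of the graph behave adversarially. We give a desire-level to every bidder--item pair
and prove a local guarantee of the same kind. The new step is to turn it into a global guarantee for
subadditive valuations, where a few bad items can destroy nearly all the value of a bundle.

Two other ingredients come from earlier work. Our update rule is a damped form of proportional
response~\cite{WZ,BDX}. The device of shrinking the supply in the configuration LP, and telescoping
over the resulting optima, was used by D\"utting, Kesselheim, and Lucier~\cite{DKL} for prophet
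inequalities.

\subsection{A Matching Lower Bound}

The ratio in Theorem~\ref{thm:upper} improves very slowly with $r$. This is unavoidable.

\begin{theorem}\label{thm:lower}
Let $N=\min\{n,m\}$ and $r\ge\log N$. Every randomized $r$-round protocol for subadditive bidders
whose messages have at most $2^{r^2}$ bits has ratio $\Omega(\sqrt{\log N/\log r})$.
\end{theorem}

Note that $2^{r^2}\ge N^{\log N}$, and that a protocol with fewer than $\log N$ rounds can be padded
with idle rounds. So when $n$ and $m$ are polynomially related, the two theorems match up to a
constant factor over the whole range of Theorem~\ref{thm:upper}.

The proof uses round elimination in the style of~\cite{ANRW,Assadi}, applied to a pointer-chasing
problem (see~\cite{NW}). In Assadi's instances, every additional round multiplies the size of the
market, which limits them to logarithmically many rounds. In ours, the size grows only polynomially
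with the number of rounds, for any fixed ratio.

\subsection{Other Implications}

In this list, $n$ and $m$ are polynomially related and communication is polynomial.

\begin{enumerate}
\item[(C1)] There are constants $\alpha_0,c>0$ such that for
$\alpha_0\le\alpha\le c\sqrt{\log n/\log\log n}$, the round complexity of an $\alpha$-approximation is
$n^{\Theta(1/\alpha^2)}$. For constant ratios, this raises the lower bound of~\cite{Assadi} from
nearly logarithmic to polynomial.

\item[(C2)] The best ratio in polylogarithmically many rounds is $\Theta(\sqrt{\log n/\log\log n})$,
and $O(\log n/\log\log n)$ rounds already achieve it.

\item[(C3)] A valuation is \emph{XOS} if it is a maximum of nonnegative additive functions. For XOS
bidders, our protocol has constant ratio after $O(\log n)$ rounds (Theorem~\ref{thm:xos}), where the
ratio in~\cite{DNO} is polylogarithmic. Thus the round complexities of constant approximation for XOS
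and for subadditive bidders are exponentially far apart.

\item[(C4)] Theorem~\ref{thm:lower} covers every iterative auction or parallel algorithm that asks
polynomially many value or demand queries per round. By Theorem~\ref{thm:feige} below, even finding a
constant-factor solution of the configuration LP takes polynomially many such rounds. Explicitly given
packing LPs, by comparison, can be approximated in polylogarithmic parallel time~\cite{LN}.
\end{enumerate}

\section{Warm Up: Dividing the Items into Shares}

This section introduces the response of a bidder to a given share of the items. It then explains why
a local guarantee about these responses does not immediately bound the welfare.

\paragraph{Fractional Solutions} A \emph{fractional solution} specifies a distribution of a random
bundle $S_i$ for each bidder $i$. Its \emph{value} is $\sum_i\E[v_i(S_i)]$. It is \emph{$q$-thin} if
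$\sum_i\Pr[j\in S_i]\le q$ for every item $j$. Let $\Phi(q)$ be the maximum value of a $q$-thin
solution. Then $\Phi$ is nondecreasing, $\Phi(1)$ is the optimum of the configuration LP, and
$\OPT\le\Phi(1)$. We use one external result.

\begin{theorem}[Feige~\cite{Feige}]\label{thm:feige}
There is a randomized procedure that is given only a $1$-thin solution, with no access to the
valuations, and outputs an allocation. For subadditive valuations, the expected welfare of this
allocation is at least half the value of the solution.
\end{theorem}

\paragraph{Responses} Suppose bidder $i$ is offered a share $p(i,j)>0$ of each item $j$. It can solve
\[
V(i)=\max\Big\{\sum_S x_S\,v_i(S)\;:\;x\ge0,\ \ \sum_S x_S\le1,\ \
\sum_{S\ni j}x_S\le p(i,j)\text{ for all }j\Big\}.
\]
An optimal dual solution consists of a number $u(i)\ge0$ and \emph{prices} $\pi(i,j)\ge0$ satisfying
\begin{equation}\label{eq:dual}
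v_i(S)\le u(i)+\sum_{j\in S}\pi(i,j)\quad\text{for all }S,
\qquad\qquad V(i)=u(i)+\sum_j p(i,j)\,\pi(i,j).
\end{equation}
The \emph{response} of the bidder consists of $V(i)$ and basic optimal primal and dual solutions,
with ties broken in a fixed way. The primal solution has at most $m+1$ nonzero entries. So the
response has polynomial length whenever the shares do. We view $x$ as a distribution over bundles,
with any leftover probability on $\emptyset$.

\subsection{Choosing the Shares: Take 1}

Let $O_1,\dots,O_n$ be an optimal allocation. With equal shares $p(i,j)=1/n$, bidder $i$ can take
$O_i$ with probability $1/n$. This gives ratio $O(n)$ in one round.

The prices show what better shares would look like. Suppose that for every $i$ and $j\in O_i$, the
price $\pi(i,j)$ is at most $K\ge1$ times the share-weighted average price of item $j$. Applying
\eqref{eq:dual} to the sets $O_i$ then gives $\OPT\le K\sum_iV(i)$. This suggests giving more of an
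item to the bidders who price it above average. But that changes the prices of other items, and we
cannot expect all pairs to be well priced in the same round.

\subsection{Choosing the Shares: Take 2}

A more modest goal is that \emph{each} pair be well priced in \emph{most} rounds. For additive or XOS
bidders, this suffices by averaging over the rounds. For subadditive bidders it does not, as the next
function shows. It is a set cover function, a standard source of subadditive valuations that are far
from XOS~\cite{Feige,BR}.

Let $d>\gamma\ge1$ be integers. For a family $\mathcal J$ of $\gamma$-element subsets of $[d]$, define
\[
\tau(\mathcal J)=\min\{|X| : X\subseteq[d]\text{ and no }J\in\mathcal J\text{ contains }X\}.
\]

\begin{claim}\label{clm:tau}
The function $\tau$ is monotone and subadditive, with $\tau(\emptyset)=0$. The family of all
$\gamma$-subsets has value $\gamma+1$. If some $t\in[d]$ lies in no member of $\mathcal J$, then
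$\tau(\mathcal J)\le1$.
\end{claim}
\begin{proof}
Monotonicity is clear, and $X=\emptyset$ works for the empty family. If $X$ works for $\mathcal J$
and $X'$ works for $\mathcal J'$, then $X\cup X'$ works for $\mathcal J\cup\mathcal J'$. A set $X$ is
contained in no $\gamma$-subset exactly when $|X|>\gamma$. For the last statement, take $X=\{t\}$.
\end{proof}

Think of the $\gamma$-subsets as the items of $O_i$, and suppose that in round $t\in[d]$ the
overpriced items are those containing $t$. Each item is then overpriced in only a $\gamma/d$ fraction
of the rounds. Yet in every round, the well-priced part of $O_i$ is worth only $1$ out of $\gamma+1$.
Section~\ref{sec:global} limits the damage that this pattern can do. Section~\ref{sec:lower} shows
that no protocol escapes it.

\section{The New Protocol and Its Local Guarantee}

\paragraph{The Intuition} We use the shares as desire-levels. In each round, a pair $(i,j)$ is in one
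of two situations. If its price is moderate, then \eqref{eq:dual} accounts for the contribution of $j$
to any bundle of $i$, and the round is golden for this pair. If its price is far above average, its
desire-level jumps. Desire-levels are bounded and fall only gradually, so jumps must be rare. As
in~\cite{Ghaffari}, this argument looks at one desire-level at a time.

\begin{mdframed}[backgroundcolor=gray!20]
\textbf{The Protocol}: Fix a number of rounds $T$, and set $p_1(i,j)=1/n$ for all $i,j$. In round $t$,
each bidder $i$ announces its response to the shares $p_t(i,\cdot)$, including $V_t(i)$, $u_t(i)$ and
the prices $\pi_t(i,\cdot)$. Everyone then computes, for each item $j$,
\[
\bar\pi_t(j)=\frac{\sum_i p_t(i,j)\,\pi_t(i,j)}{\sum_i p_t(i,j)},
\qquad\qquad
p_{t+1}(i,j)=p_t(i,j)\cdot\frac{R_t(j)+\pi_t(i,j)}{R_t(j)+\bar\pi_t(j)},
\]
and rounds $p_{t+1}(i,j)$ up to a multiple of $1/(nT)$. If $\bar\pi_t(j)=0$, the shares of $j$ stay
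unchanged. The damping term $R_t(j)$ has two versions:
\[
\text{\emph{fast}: }R_t(j)=\bar\pi_t(j);\qquad\qquad
\text{\emph{slow}: }R_t(j)=\frac1\Lambda\sum_{s\le t}\bar\pi_s(j),
\text{ where }\Lambda=\lceil\ln(2nT)\rceil.
\]
At the end, the planner picks a round attaining $W=\max_t\sum_iV_t(i)$, halves the primal solutions
of that round, and applies Theorem~\ref{thm:feige}.
\end{mdframed}

The fast version handles up to polylogarithmically many rounds. The slow version is needed to profit
from larger $r$.

\paragraph{The Analysis} Before rounding, the update preserves $\sum_ip_t(i,j)$ and keeps all shares
positive. Rounding adds at most $1/T$ to this sum. Hence, for all $t\le T+1$,
\begin{equation}\label{eq:inv}
p_t(i,j)\ge\frac1{nT}\qquad\text{and}\qquad 1\le\sum_ip_t(i,j)\le2 .
\end{equation}
The shares have few bits, so the communication is polynomial. The halved solution is $1$-thin, so
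\emph{the expected welfare is at least $W/4$}. Moreover, \eqref{eq:inv} gives
$\bar\pi_t(j)\le\sum_ip_t(i,j)\pi_t(i,j)$. Together with \eqref{eq:dual}, this shows that for every
round $t$,
\begin{equation}\label{eq:budget}
\sum_iu_t(i)+\sum_j\bar\pi_t(j)\le W .
\end{equation}

Let $\lambda=\log(2n)$. In the fast version, call round $t$ \emph{$K$-golden} for $(i,j)$ if
$\pi_t(i,j)\le K\bar\pi_t(j)$. The next two lemmas use only the update rule of the single item $j$.
They hold even if all reported prices are nonnegative numbers chosen by an adversary.

\begin{lemma}\label{lem:fast}
In the fast version, for every pair $(i,j)$, every $K>1$ and every $L\le T$, at most
$(L+\lambda)/\log K$ of the first $L$ rounds fail to be $K$-golden for $(i,j)$.
\end{lemma}
\begin{proof}
Every round multiplies the desire-level by at least $1/2$. A round that is not $K$-golden multiplies
it by at least $K/2$. If $h$ of the first $L$ rounds are not $K$-golden, then
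$2\ge p_{L+1}(i,j)\ge K^h2^{-L}/n$. Now take logarithms.
\end{proof}

For the slow version, we use a multiplicative weights argument with a shrinking learning rate, of a
kind familiar from online learning~\cite{CMS}.

\begin{lemma}\label{lem:slow}
In the slow version, for every pair $(i,j)$, we can declare all but at most $5\Lambda^2$ rounds golden
for $(i,j)$ in such a way that
\[
\sum_{t\text{ golden for }(i,j)}\pi_t(i,j)\;\le\;5\sum_{t=1}^T\bar\pi_t(j).
\]
\end{lemma}
\begin{proof}
We drop $i$ and $j$ from the notation. Let $P_t=\sum_{s\le t}\bar\pi_s$. Call round $t$ \emph{early}
if $P_t\le P_T/(2nT)$, and \emph{late} otherwise. By \eqref{eq:inv}, we have
$\pi_t\le2nT\,\bar\pi_t$. The early rounds form a prefix, so their prices sum to at most $P_T$. We
declare them all golden. If no round is late, we are done.

Otherwise, let $t_0,\dots,T$ be the late rounds. Put $\ell_t=\ln(2/p_t)$, which lies in $[0,\Lambda]$
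by \eqref{eq:inv}. For late $t$, put $\rho_t=\Lambda\pi_t/P_t$. The update rule gives
\begin{equation}\label{eq:step}
\ln(1+\rho_t)\le\ell_t-\ell_{t+1}+\Lambda\bar\pi_t/P_t .
\end{equation}
We declare a late round golden if $\rho_t\le1$.

First we count the other late rounds. We have $\bar\pi_{t_0}/P_{t_0}\le1$, and
$\bar\pi_t/P_t\le\ln(P_t/P_{t-1})$ for $t>t_0$. Also $P_T/P_{t_0}<2nT$. Summing \eqref{eq:step}
therefore gives $\sum_{t\ge t_0}\ln(1+\rho_t)\le\Lambda+\Lambda(1+\Lambda)\le3\Lambda^2$. So at most
$3\Lambda^2/\ln2\le5\Lambda^2$ late rounds have $\rho_t>1$.

Next we bound the prices in the golden late rounds. Summation by parts gives
\[
\sum_{t\ge t_0}P_t(\ell_t-\ell_{t+1})\le P_{t_0}\ell_{t_0}+\sum_{t>t_0}(P_t-P_{t-1})\ell_t
\le\Lambda P_T .
\]
Multiplying \eqref{eq:step} by $P_t$ and summing, we get
$\sum_{t\ge t_0}P_t\ln(1+\rho_t)\le2\Lambda P_T$. All terms on the left are nonnegative, and a golden
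term is at least $P_t\rho_t/2=\Lambda\pi_t/2$. Hence the prices in the golden late rounds sum to at
most $4P_T$.
\end{proof}

\section{The Global Guarantee}\label{sec:global}

We now prove Theorem~\ref{thm:upper} by bounding $\Phi(1)/W$. The plan is to take a fractional
solution and remove from each bundle the items that are golden in a random round. By subadditivity,
this loses only about $W$ in value. By the local lemmas, it makes the solution much thinner. A thinner
solution can tolerate a larger threshold $K$, and for very large $K$ every pair has a golden round
almost immediately. At that point, a few more removals leave nothing.

The fast version comes first. For a given $K$, let $G_t(i)$ be the set of items $j$ such that round
$t$ is $K$-golden for $(i,j)$. These sets are determined by the input, since the protocol is
deterministic until its final step.

\begin{lemma}\label{lem:cheap}
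For every $q$-thin solution $(S_i)$ and every round $t$ of the fast version,
\[
\sum_i\E\big[v_i(S_i\cap G_t(i))\big]\le\max\{1,qK\}\cdot W .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:dual}, the left side is at most
\[
\sum_iu_t(i)+\sum_i\sum_{j\in G_t(i)}\Pr[j\in S_i]\,\pi_t(i,j)\le\sum_iu_t(i)+qK\sum_j\bar\pi_t(j).
\]
Now apply \eqref{eq:budget}.
\end{proof}

\begin{lemma}\label{lem:thin}
Run the fast version for $T$ rounds. For every $q>0$ and $K>1$,
\[
\Phi(q)\le\Phi(sq)+\max\{1,qK\}\cdot W,\qquad\text{where } s=\frac{1+\lambda/T}{\log K}.
\]
\end{lemma}
\begin{proof}
Let $(S_i)$ attain $\Phi(q)$. Pick $t\in[T]$ uniformly and independently of the $S_i$, and let
$S_i'=S_i\setminus G_t(i)$. Lemma~\ref{lem:fast} gives $\Pr[j\in S_i']\le s\Pr[j\in S_i]$, so
$(S_i')$ is $sq$-thin. Subadditivity gives $v_i(S_i)\le v_i(S_i')+v_i(S_i\cap G_t(i))$. Take
expectations, sum over $i$, and use Lemma~\ref{lem:cheap}.
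\end{proof}

\begin{lemma}\label{lem:finish}
Let $K\ge4$ and $L=\lfloor2\lambda/\log K\rfloor+1$. If the fast version runs for $T\ge L$ rounds,
then $\Phi(1/K)\le LW$.
\end{lemma}
\begin{proof}
Suppose some pair has no $K$-golden round among the first $L$. Then Lemma~\ref{lem:fast} gives
$L(\log K-1)\le\lambda$. As $\log K\ge2$, this implies $L\le2\lambda/\log K$, a contradiction. So for
each $i$, the sets $G_1(i),\dots,G_L(i)$ cover all items, and
$v_i(S)\le\sum_{t\le L}v_i(S\cap G_t(i))$ for every $S$. Apply Lemma~\ref{lem:cheap} with $q=1/K$ to
each of these $L$ rounds.
\end{proof}

\begin{lemma}\label{lem:thinslow}
Run the slow version for $T$ rounds. For $0<q\le1$, we have $\Phi(q)\le\Phi(5\Lambda^2q/T)+5W$.
\end{lemma}
\begin{proof}
Repeat the proof of Lemma~\ref{lem:thin}, with $G_t(i)$ defined by the golden rounds of
Lemma~\ref{lem:slow}. The new solution is $(5\Lambda^2q/T)$-thin. By \eqref{eq:dual} and
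Lemma~\ref{lem:slow}, the expected value of the removed parts is at most
\[
\frac1T\sum_t\sum_iu_t(i)+\frac1T\sum_{i,j}\Pr[j\in S_i]\cdot5\sum_t\bar\pi_t(j)
\le\frac5T\sum_t\Big(\sum_iu_t(i)+\sum_j\bar\pi_t(j)\Big).
\]
By \eqref{eq:budget}, this is at most $5W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $T_0=\lceil16\lambda/\log\lambda\rceil$, and choose $C$ so that $r\ge T_0$. We may assume
$\log\lambda\ge16$. It suffices to show $\Phi(1)=O(\sqrt{\log n/\log r})\cdot W$.

\paragraph{Case 1, $r<\log^5n$} Run the fast version for $T_0$ rounds. In Lemma~\ref{lem:thin}, we
then have $s\le\log\lambda/(8\log K)$. Let $a=\lambda^{1/4}$ and
$k=\lceil\sqrt{\lambda/\log\lambda}\,\rceil$. Starting from $q=1$, we proceed in three stages.
\begin{itemize}
\item Apply Lemma~\ref{lem:thin} $\lceil a\rceil$ times with $K=a$, so that $s\le1/2$. Halving $q$
each time, the terms $qK$ sum to at most $2a$. Thus $\Phi(1)\le\Phi(2^{-a})+(3a+1)W$.
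\item Apply it $k$ times with $K=2^a$. Now $qK\le1$ and $s\le\log\lambda/(8a)\le\lambda^{-1/8}$. Thus
$\Phi(2^{-a})\le\Phi(\lambda^{-k/8})+kW$.
\item Apply Lemma~\ref{lem:finish} with $K=\lambda^{k/8}$. Here
$L\le16\lambda/(k\log\lambda)+1\le16k+1\le T_0$. Thus $\Phi(\lambda^{-k/8})\le(16k+1)W$.
\end{itemize}
Altogether, $\Phi(1)=O(a+k)W=O(\sqrt{\log n/\log\log n})\,W$. This suffices because
$\log r=O(\log\log n)$.

\paragraph{Case 2, $\log^5n\le r\le n$} Run the slow version for $r$ rounds and, side by side with it,
the fast version for $T_0$ rounds. Let $W$ be the larger of their two values, and round the
corresponding solution. The lemmas remain true with this larger $W$.

Since $\Lambda=O(\log n)$, we have $5\Lambda^2/r\le r^{-1/2}$. Let
$k=\lceil\sqrt{\lambda/\log r}\,\rceil$. Applying Lemma~\ref{lem:thinslow} $k$ times gives
$\Phi(1)\le\Phi(r^{-k/2})+5kW$. Now apply Lemma~\ref{lem:finish} with $K=r^{k/2}$. Here
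$L\le4\lambda/(k\log r)+1\le4k+1\le T_0$. Hence $\Phi(1)\le(9k+1)W$, and $k=O(\sqrt{\log n/\log r})$.
\end{proof}

For XOS bidders, one application of Lemma~\ref{lem:cheap} is enough.

\begin{theorem}\label{thm:xos}
For XOS bidders, the fast version with $T=\lceil\log(2n)\rceil$ rounds has ratio at most $128$.
\end{theorem}
\begin{proof}
Let $(O_i)$ be an optimal allocation. For each $i$, pick a nonnegative additive function $a_i\le v_i$
with $a_i(O_i)=v_i(O_i)$. Take $K=16$. By Lemma~\ref{lem:fast}, at least half of the rounds are
$K$-golden for each pair. So for a uniformly random $t$, Lemma~\ref{lem:cheap} gives
\[
\OPT/2\le\E\sum_ia_i(O_i\cap G_t(i))\le\E\sum_iv_i(O_i\cap G_t(i))\le16W .
\]
The expected welfare is at least $W/4\ge\OPT/128$.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

\paragraph{The Intuition} We build a market in which the pattern of Claim~\ref{clm:tau} is forced.
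Each bidder has one candidate bundle for every root-to-leaf path in a labeled binary tree. A hidden
path leads to a bundle that almost surely nobody else needs. A path that leaves the hidden one at
level $t$ runs into a scarce set of items, and without these items its bundle is worth at most $1$.
No bidder can recognize the scarce items on its own. The bidders can find them by comparing labels,
but only a limited number of levels per round.

\paragraph{The Items} Let $\gamma=\lfloor\frac14\sqrt{\log N/\log r}\rfloor$. If $\gamma<2$,
Theorem~\ref{thm:lower} is trivial, so assume $\gamma\ge2$. Set
\[
d=r^4,\qquad\beta=d^{3\gamma},\qquad n'=\beta^\gamma/d^{\gamma+1},\qquad Q=d^\gamma\beta^{\gamma-1}.
\]
Then $1\le Q=n'd^{1-\gamma}\le n'/d$. Also $3\gamma\le d$, because $r\ge\log N$.

An item is a pair consisting of a $\gamma$-subset $J\subseteq[d]$ and a map $J\to[\beta]$. We say that
the item \emph{carries} $(t,\sigma)$ if $t\in J$ and the map sends $t$ to $\sigma$. There are $n'$
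bidders. Both $n'$ and the number of items are at most
$d^\gamma\beta^\gamma\le r^{16\gamma^2}\le N$. We reach exactly $n$ bidders and $m$ items by adding
worthless items and bidders with zero valuations, and we ignore these from now on.

A word $w\in[\beta]^d$ determines one item $w|_J$ for every $\gamma$-subset $J$. It also determines
the valuation
\[
v_w(S)=\tau\big(\{J: w|_J\in S\}\big).
\]

\paragraph{The Bidders} For $h\ge1$, let $\mathcal D_h$ be the following distribution. Draw a uniformly
random word $z\in[\beta]^h$. Independently for each bidder $i\in[n']$, take a complete binary tree of
depth $h$, pick a uniformly random \emph{hidden path} from the root to a leaf, and label the non-root
nodes as follows. For each $t\in[h]$, the sibling of the depth-$t$ node of the hidden path gets the
label $z_t$. Every other node gets an independent uniform label from $[\beta]$. Bidder $i$ sees only
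its own labeled tree.

Each root-to-leaf path spells a word. The hidden path of bidder $i$ spells its \emph{hidden word}
$w^i$. The hidden words are independent and uniform. For a single bidder, since $z$ is uniform, all
the labels of its tree are independent and uniform, and they are independent of its hidden path.

The hard input is drawn from $\mathcal D_d$. We let $v_i=\max_wv_w$, where $w$ ranges over the words
spelled in the tree of bidder $i$. A maximum of subadditive functions is subadditive. So by
Claim~\ref{clm:tau}, $v_i$ is a valid valuation, with values in $\{0,\dots,\gamma+1\}$.

\begin{lemma}\label{lem:opt}
$\E[\OPT]\ge\gamma n'$.
\end{lemma}
\begin{proof}
The probability that $w^i$ agrees with some other hidden word on some $\gamma$-subset of the positions
is at most $n'd^\gamma\beta^{-\gamma}=1/d$. Give every bidder $i$ for which this does not happen all
the items $w^i|_J$. These bundles are disjoint, and each is worth $\gamma+1$ to its owner. Finally,
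$(1-1/d)(\gamma+1)\ge\gamma$.
\end{proof}

To bound the welfare of a protocol, we use the following \emph{guessing game} on $\mathcal D_h$. After
the communication, the planner outputs lists $\Sigma_1,\dots,\Sigma_{n'}\subseteq[\beta]$ of total
size at most $Q\beta$. Its \emph{score} is the number of bidders $i$ such that the last symbol of
$w^i$ lies in $\Sigma_i$.

\begin{lemma}\label{lem:elim}
Let $k\ge1$, $s\ge0$ and $h\ge sk+1$ be integers. Every randomized $s$-round protocol with $c$-bit
messages has expected score at most $Q+s\,n'^2\sqrt{c/2^k}$ on $\mathcal D_h$.
\end{lemma}

The proof is a round elimination argument, given in Appendix~\ref{app:elim}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let an $r$-round protocol with $c\le2^{r^2}$ bits per message output the bundles $S_1,\dots,S_{n'}$.
Let $\Sigma_i$ be the set of symbols $\sigma$ such that some item of $S_i$ carries $(d,\sigma)$. The
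bundles are disjoint, and at most $d^{\gamma-1}\beta^\gamma\le Q\beta$ items have $d\in J$. So these
lists are a legal output in the guessing game.

Apply Lemma~\ref{lem:elim} with $s=r$, $h=d$ and $k=r^3-1$. As $n'\le N\le2^r$, we have
\[
r\,n'^2\sqrt{c/2^k}\le r\cdot2^{2r+(r^2-r^3+1)/2}\le1 .
\]
So the expected score is at most $Q+1$.

Call an item \emph{scarce} if it carries $(t,z_t)$ for some $t$. There are at most
$d\cdot d^{\gamma-1}\beta^{\gamma-1}=Q$ scarce items, so at most $Q$ bidders receive one.

Now suppose that $v_i(S_i)\ge2$, and pick a path in the tree of $i$ whose word $w$ has
$v_w(S_i)\ge2$. By Claim~\ref{clm:tau}, for every $t\in[d]$ the bundle $S_i$ contains an item carrying
$(t,w_t)$. If the path first leaves the hidden path at depth $t$, then $w_t=z_t$, and bidder $i$ has a
scarce item. Otherwise, it is the hidden path. Taking $t=d$ then shows that bidder $i$ contributes to
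the score.

Thus the expected number of bidders with value at least $2$ is at most $2Q+1\le3n'/d$. The expected
welfare is therefore at most $n'+\gamma\cdot3n'/d\le2n'$. By Lemma~\ref{lem:opt}, the ratio of the
protocol is at least $\gamma/2=\Omega(\sqrt{\log N/\log r})$.
\end{proof}

\section{Concluding Remarks}

We showed that, beyond the threshold of about $\log n/\log\log n$ rounds, the best ratio for
subadditive bidders in $r$ rounds is $\Theta(\sqrt{\log n/\log r})$, when $n$ and $m$ are polynomially
related. Desire-levels and a count of golden rounds achieve this ratio. The same count gives a
constant ratio for XOS bidders in logarithmically many rounds.

Some questions remain. Below the threshold, we do not close the gap between the exponents $1/(r+1)$
of~\cite{DNO} and $1/(2r+1)$ of~\cite{Assadi}. Our upper bound depends on $n$ and our lower bound on
$\min\{n,m\}$, so they need not match when there are superpolynomially more bidders than items. We
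also have not optimized the constants, and it would be interesting to know which power of $n$ is needed
for a ratio close to Feige's $2$.

\appendix
\section{Round Elimination, Following Alon et al.\ and Assadi}\label{app:elim}

Here we adapt the method of~\cite{ANRW,Assadi} to our trees. A bidder does not know which of its $2^k$
subtrees at depth $k$ contains the hidden path. Its first message therefore says almost nothing about
that subtree, and can be replaced by a publicly sampled message.

\begin{proof}[Proof of Lemma~\ref{lem:elim}]
We use induction on $s$. If $s=0$, the lists are independent of the input. The last symbol of each
$w^i$ is uniform, so the expected score is $\E\sum_i|\Sigma_i|/\beta\le Q$.

Let $s\ge1$. By fixing all its randomness, we may assume that the protocol is deterministic. For
bidder $i$, define the following.
\begin{itemize}
\item $H_i$ is the labeling of the first $k$ levels of its tree.
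\item $X_{i,b}$, for $b\in\{0,1\}^k$, is the labeled subtree below the depth-$k$ node $b$, without the
label of $b$ itself.
\item $A_i$ is the depth-$k$ node of its hidden path, and $Y_i=X_{i,A_i}$.
\item $M_i$ is its first message, which is a function of $H_i$ and $(X_{i,b})_b$.
\end{itemize}
Let $G=(H_i,A_i)_i$, and let $Y$ consist of the trees $Y_i$ together with their hidden paths. Then $Y$
has distribution $\mathcal D_{h-k}$ and is independent of $G$. Given $(G,Y)$, the \emph{other
subtrees} $X_{i,b}$ with $b\ne A_i$ are uniformly labeled and mutually independent.

\paragraph{The first message reveals little} For a single bidder $i$, the variables $A_i$, $H_i$ and
$X_{i,b}$ (for all $b$) are mutually independent, and $A_i$ is uniform. Hence
\[
I(M_i;Y_i\mid H_i,A_i)=2^{-k}\sum_bI(M_i;X_{i,b}\mid H_i)
\le2^{-k}\,I\big(M_i;(X_{i,b})_b\mid H_i\big)\le c/2^k .
\]
Let $\mu_i$ be the conditional law of $M_i$ given $(H_i,A_i,Y_i)$, and let $\nu_i$ be its conditional
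law given only $(H_i,A_i)$. By Pinsker's inequality and Jensen's inequality, the expected total
variation distance between $\mu_i$ and $\nu_i$ is at most $\sqrt{c/2^k}$.

Given $(G,Y)$, the messages $M_i$ are independent with laws $\mu_i$. Let $M'=(M_i')_i$ be drawn, given
$G$ and independently of $Y$, from the product of the laws $\nu_i$. The distance between two product
measures is at most the sum of the distances between their factors. So $(G,Y,M)$ and $(G,Y,M')$ have
total variation distance at most $n'\sqrt{c/2^k}$.

\paragraph{The shorter protocol} On an input $Y$ from $\mathcal D_{h-k}$, the parties sample $G$ and
$M'$ with public randomness. Bidder $i$ then privately samples its other subtrees from their
conditional law given $H_i$, $A_i$, $Y_i$ and $M_i=M_i'$. If this law is undefined, it picks them
arbitrarily. The parties treat $M'$ as the first round of the original protocol, run the remaining
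$s-1$ rounds, and output the resulting lists.

In the original protocol, given $(G,Y,M)$, the other subtrees of different bidders are independent and
have exactly the conditional laws used above. Since $h-k\ge1$, the last symbols of the hidden words
are determined by $Y$, and they are the same in both games. So the two scores are generated from
$(G,Y,M)$ and $(G,Y,M')$ by the same random process. Scores lie in $[0,n']$, and thus their
expectations differ by at most $n'^2\sqrt{c/2^k}$. As $h-k\ge(s-1)k+1$, the induction hypothesis
applies to the shorter protocol, which completes the proof.
\end{proof}

\end{document}
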